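\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\RL}{R^\Lambda}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
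\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Hard Lefschetz theorems for KLR algebras]
{Hard Lefschetz theorems for Khovanov-Lauda-Rouquier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hard Lefschetz theorem and the Hodge-Riemann relations for
the spaces of homomorphisms between indecomposable projective modules over
symmetric cyclotomic Khovanov-Lauda-Rouquier algebras in characteristic
zero. We also prove that the Jantzen filtration of a convolution product of
arbitrary simple modules is its grading filtration.
\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Lascoux-Leclerc-Thibon (\cite{LLT}), proved by Ariki
(\cite{A}), expresses the decomposition numbers of Hecke algebras at roots
of unity as the values at $q=1$ of polynomials coming from the global basis.
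The variable $q$ found its meaning when Khovanov-Lauda and Rouquier
constructed the graded algebras $R(\beta)$ (\cite{KL,R08}), and
Brundan-Kleshchev identified the blocks of cyclotomic Hecke algebras with
cyclotomic quotients $\RL(\beta)$ of them (\cite{BK}). In symmetric type and
characteristic zero, the indecomposable projective $\RL(\beta)$-modules give
the global basis of the irreducible highest weight module $V(\La)$
(\cite{VV,R12,KK}).

Kashiwara proved in \cite{K12} that the induction and restriction functors
between the algebras $\RL(\beta)$ are biadjoint. As a consequence,
$\RL(\beta)$ is a symmetric algebra, with a trace form of degree $-2d$, where
$$d=(\La|\beta)-(\beta|\beta)/2$$
(\cite{SVV,W17}). Hence, for indecomposable projective modules $P$ and $P'$
with the standard gradings, the space $\HOM(P,P')$ lies in degrees
$0,\ldots,2d$ and carries a perfect pairing. For $\mathfrak{sl}_2$ this space
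is the cohomology of a Grassmannian, and the pairing is Poincar\'e duality.
In general the center of $\RL(\beta)$ is related to the cohomology of a
quiver variety (\cite{SVV,HMSW}). One is led to ask whether $\HOM(P,P')$ has
the other basic properties of the cohomology of a projective variety. For
Soergel modules these properties are theorems of Elias-Williamson
(\cite{EW14}), and Webster proposed in \cite{W15} to bring their Hodge theory
to categorified quantum groups.

Our first result answers this question. For positive rational numbers
$\theta_i$ ($i\in I$), consider the central element
$$p_\theta=\sum_{\nu}\sum_k\theta_{\nu_k}x_ke(\nu).$$
We prove that {\em $\HOM(P,P')$ satisfies the hard Lefschetz theorem and the
Hodge-Riemann relations with respect to $p_\theta$}
(Theorem~\ref{th:main}). In particular all graded Cartan numbers are
unimodal. It also follows that $q$ can be seen in the {\em ungraded} Hecke
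algebra: on an indecomposable projective module, the filtration defined by
the Brundan-Kleshchev grading is the monodromy filtration of the full twist.
On a block of weight $d$, the largest Jordan block of the full twist has size
exactly $d+1$ (Corollary~\ref{cor:Hecke}).

Our second result is a local counterpart of the first. The R-matrix of
Kang-Kashiwara-Kim (\cite{KKK}) defines a Jantzen filtration on a convolution
product $M_1\circ\cdots\circ M_m$ of simple modules. We prove that {\em this
filtration coincides with the grading filtration, for arbitrary simple
modules} (Theorem~\ref{th:Jantzen}). Its layers are therefore semisimple, and
the order of the pole of the inverse R-matrix can be read off from a product
of elements of the upper global basis.

\bigskip
We deduce both results from relative hard Lefschetz theorems on spaces of
quiver representations. These spaces describe $R(\beta)$ and not
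$\RL(\beta)$. To reach the latter, we show that every indecomposable
projective $\RL(\beta)$-module is a direct summand of the restriction of a
{\em simple} module (Lemma~\ref{lem:zero}). For the second result, the
classical proof of the Jantzen conjectures (\cite{BB,BL}) does not apply
directly, because the relevant action of $\Gm$ has weights of both signs. We
make it contracting by a partial Fourier transform. This may create irregular
singularities, so we use the hard Lefschetz theorem of Mochizuki (\cite{Mo}).

\smallskip
The closest earlier works are the following. Lemma~\ref{lem:zero} rests on
Demazure modules (\cite{K93}); Fang-He use them in a similar way to prove
positivity properties of canonical bases (\cite{FHe1,FHe2}). The analogue of
Proposition~\ref{prop:global} for Soergel bimodules is in \cite{EW21}. For
two simple modules one of which is real, the image of the R-matrix and its
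degree are determined in \cite{KKKO}. Fujita-Hernandez (\cite{FH}) introduced
Jantzen filtrations for products of the cuspidal modules attached to a
reduced word. They conjectured that these recover the $q$-deformed
multiplication, and proved it for words adapted to a quiver, following an
idea of Grojnowski. Corollary~\ref{cor:R}\,(iv) treats filtrations of their
type without a hypothesis on the simple factors.

Our theorems are limited to symmetric Cartan matrices, characteristic zero and
the parameters \eqref{eq:Q}. The proofs use geometry, and we do not obtain an
algebraic proof in the manner of \cite{EW14}.

\bigskip
Section 2 fixes notation for the algebras $R(\beta)$. Section 3 recalls the
cyclotomic quotients and states the results. In Section 4 we reduce them to
two statements (Propositions~\ref{prop:global} and \ref{prop:local}), which
are proved in Section 5.

\section{The Khovanov-Lauda-Rouquier algebra}

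\subsection{Cartan data}
Fix a symmetric generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with $I$
finite, and a Cartan datum with linearly independent simple roots $\al_i$ and
simple coroots $h_i$. The invariant form satisfies $(\al_i|\al_j)=a_{ij}$. We
write $P^+$ for the set of dominant weights and put
$Q^+=\sum_i\Z_{\ge0}\al_i$. For $\beta\in Q^+$ of height $n$, let $I^\beta$ be
the set of $\nu\in I^n$ with $\sum_k\al_{\nu_k}=\beta$.

\subsection{Definition of the algebra}
Let $\cor$ be a field of characteristic zero. Choose a quiver with vertex set
$I$, without loops, and with $m_{ij}$ arrows from $i$ to $j$, where
$m_{ij}+m_{ji}=-a_{ij}$ for $i\ne j$. Put $Q_{ii}=0$ and
\begin{equation}\label{eq:Q}
Q_{ij}(u,v)=(-1)^{m_{ij}}(u-v)^{-a_{ij}}\qquad(i\ne j).
\end{equation}

\begin{Def}[\cite{KL,R08}]
The algebra $R(\beta)$ is generated over $\cor$ by orthogonal idempotents
$e(\nu)$ $(\nu\in I^\beta)$ with sum $1$, elements $x_1,\ldots,x_n$ commuting
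with each other and with the $e(\nu)$, and $\tau_1,\ldots,\tau_{n-1}$, subject
to
\begin{align*}
&\tau_le(\nu)=e(s_l\nu)\tau_l,\qquad
\tau_k\tau_l=\tau_l\tau_k\quad(|k-l|>1),\\
&\tau_l^2e(\nu)=Q_{\nu_l,\nu_{l+1}}(x_l,x_{l+1})e(\nu),\\
&(\tau_lx_k-x_{s_l(k)}\tau_l)e(\nu)
=\delta_{\nu_l,\nu_{l+1}}(\delta_{k,l+1}-\delta_{k,l})e(\nu),\\
&(\tau_{l+1}\tau_l\tau_{l+1}-\tau_l\tau_{l+1}\tau_l)e(\nu)\\
&\qquad=\delta_{\nu_l,\nu_{l+2}}
\frac{Q_{\nu_l,\nu_{l+1}}(x_l,x_{l+1})-Q_{\nu_l,\nu_{l+1}}(x_{l+2},x_{l+1})}
{x_l-x_{l+2}}e(\nu).
\end{align*}
It is graded by $\deg x_k=2$ and $\deg\tau_le(\nu)=-a_{\nu_l,\nu_{l+1}}$.
\end{Def}

Replacing the signs in \eqref{eq:Q} by other non-zero constants gives an
isomorphic algebra, by a rescaling of the $\tau_le(\nu)$. Let $\psi$ be the
anti-involution fixing all the generators. For
$\theta\in\Q_{>0}^I$, the element $p_\theta$ of the introduction is central,
has degree $2$ and is fixed by $\psi$.

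All modules are graded. We set $(qM)_n=M_{n-1}$, and $\HOM$ is the graded
space spanned by the homogeneous homomorphisms. For a finite-dimensional
module $M$, the dual space $M^*$ is a module by $\psi$. Let $e(\beta,\gamma)$
be the unit of the subalgebra $R(\beta)\otimes R(\gamma)$ of
$R(\beta+\gamma)$. The convolution product is
$$M\circ M'=R(\beta+\gamma)e(\beta,\gamma)
\otimes_{R(\beta)\otimes R(\gamma)}(M\otimes M').$$
For finite-dimensional modules we have (\cite{LV})
\begin{equation}\label{eq:dual}
(M\circ M')^*\simeq q^{(\beta|\gamma)}M'^*\circ M^*.
\end{equation}

\subsection{The grading filtration}
Simple $R(\beta)$-modules are finite-dimensional and absolutely simple, and
each has a unique self-dual shift (\cite{KL}). Let $L_b$ ($b\in B(\beta)$) be
the self-dual simple modules and $P_b$ their projective covers. All of them
are defined over $\Q$.

\begin{Thm}[\cite{VV,R12}]\label{th:VV}
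The classes of the $P_b$ form the lower global basis, and those of the $L_b$
the upper global basis. The space $\HOM(P_b,P_{b'})$ vanishes in negative
degrees and has dimension $\delta_{b,b'}$ in degree zero.
\end{Thm}

For a module $M$ put $M[b]=\HOM(P_b,M)$. The functors $M\mapsto M[b]$ are
exact and together faithful. Let $\Gamma^nM$ be the sum of the images of all
homogeneous maps $P_b\to M$ of degree at least $n$, for all $b$. We call
$\Gamma$ the {\em grading filtration}. Theorem~\ref{th:VV} gives
\begin{equation}\label{eq:Gamma}
(\Gamma^nM)[b]=M[b]_{\ge n},
\end{equation}
and shows that $\Gamma^nM/\Gamma^{n+1}M$ is a direct sum of modules $q^nL_b$.

\subsection{Contravariant forms}\label{ss:forms}
A {\em contravariant form with center $d$} on a finite-dimensional module $M$
is a non-degenerate bilinear form such that $(au,v)=(u,\psi(a)v)$, and
$(M_m,M_n)=0$ unless $m+n=2d$. The module $L_b$ has such a form with center
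$0$, unique up to a scalar.

A contravariant form on $M$ induces a form on $M[b]$ as follows. Write
$P_b\simeq q^mR(\beta)e_b$, where $e_b$ is an idempotent of degree zero in
$e(\nu)R(\beta)e(\nu)$ for some $\nu$. Since $L_b$ is self-dual, we also have
$P_b\simeq q^{-m}R(\beta)\psi(e_b)$. An isomorphism from the second model to
the first is the right multiplication by an element
$a_b\in\psi(e_b)R(\beta)e_b$ of degree $-2m$, which is unique up to a scalar
by Theorem~\ref{th:VV}. On $M[b]=q^{-m}e_bM$ we set
\begin{equation}\label{eq:form}
\langle u,v\rangle=(u,a_bv).
\end{equation}
This is a perfect pairing with center $d$. Up to a scalar it does not depend
on the choices.

If $M$ is an $R(\beta+\gamma)$-module, $b\in B(\beta)$ and $c\in B(\gamma)$,
the elements $e_b\otimes e_c$ and $a_b\otimes a_c$ define in the same way a
pairing on
$$M[b,c]=\HOM(P_b\circ P_c,M).$$

\subsection{Lefschetz operators}
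\begin{Def}\label{def:HL}
Let $H$ be a finite-dimensional graded vector space and $\ell$ an operator of
degree $2$.
\begin{enumerate}[{\rm(i)}]
\item $(H,\ell)$ satisfies {\em hard Lefschetz with center $d$} if
$\ell^j\colon H_{d-j}\to H_{d+j}$ is bijective for all $j\ge0$.
\item Assume in addition that $\cor=\R$, that $H$ lies in degrees of one
parity, and that $\ell$ is self-adjoint for a pairing with center $d$. The
{\em Hodge-Riemann relations} hold if there is a sign $\epsilon$ such that,
for every $j\ge0$, the form
$\epsilon(-1)^{\lfloor j/2\rfloor}\langle u,\ell^jv\rangle$ is symmetric and
positive definite on $H_{d-j}\cap\Ker\ell^{j+1}$.
\end{enumerate}
\end{Def}

Neither property changes when $\ell$ or the pairing is multiplied by a
non-zero scalar. Both pass to a direct summand of $H$ as a graded
$\cor[\ell]$-module, with the restricted pairing. Property (i) says that every
homogeneous Jordan block of $\ell$ is centered at degree $d$.

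\section{The cyclotomic algebras and the main results}

\subsection{Definition of the cyclotomic algebras}
For $\La\in P^+$, let $\RL(\beta)$ be the quotient of $R(\beta)$ by the ideal
generated by the elements $x_1^{\langle h_{\nu_1},\La\rangle}e(\nu)$. Put
$$d=d(\La,\beta)=(\La|\beta)-(\beta|\beta)/2,\qquad
P^\La_b=\RL(\beta)\otimes_{R(\beta)}P_b,$$
and let $B^\La(\beta)$ be the set of $b$ with $P_b^\La\ne0$. These $P_b^\La$
are, up to shift, the indecomposable projective $\RL(\beta)$-modules. The
space $\HOM(P_b^\La,P_{b'}^\La)=P_{b'}^\La[b]$ is a quotient of
$\HOM(P_b,P_{b'})$.

Let $E_i^\La(N)=e(\beta,\al_i)N$ be the restriction from $\RL(\beta+\al_i)$ to
$\RL(\beta)$, and let $F_i^\La$ be its left adjoint.

\begin{Thm}[\cite{KK}]\label{th:KK}
The functors $E_i^\La$ and $F_i^\La$ preserve finitely generated projective
modules. After extension of scalars to $\Q(q)$, the Grothendieck group of
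these modules over $\bigoplus_\beta\RL(\beta)$ is $V(\La)$, with $\RL(\beta)$
giving the weight $\La-\beta$. On each weight space, $E_i^\La$ and $F_i^\La$
act as the Chevalley generators $e_i$ and $f_i$ up to powers of $q$.
\end{Thm}

Composing the counits of the second adjunction of \cite{K12} gives a trace
form on $\RL(\beta)$.

\begin{Thm}[\cite{K12,SVV,W17}]\label{th:sym}
The algebra $\RL(\beta)$ is a finite-dimensional symmetric algebra with a
symmetrizing form of degree $-2d$.
\end{Thm}

Therefore $(P_b^\La)^*\simeq q^{-2d}P_b^\La$. So $P_b^\La$ has a contravariant
form with center $d$, unique up to a scalar by Theorem~\ref{th:VV}. We give
$\HOM(P_b^\La,P_{b'}^\La)$ the pairing \eqref{eq:form}.

\subsection{The hard Lefschetz theorem}
\begin{Thm}\label{th:main}
Let $b,b'\in B^\La(\beta)$ and $\theta\in\Q_{>0}^I$. The space
$\HOM(P_b^\La,P_{b'}^\La)$ with the operator $p_\theta$ satisfies hard
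Lefschetz with center $d$. If $\cor=\R$, it satisfies the Hodge-Riemann
relations.
\end{Thm}

The characteristic matters. For $\mathfrak{sl}_2$, $\langle h,\La\rangle=4$
and $\beta=2\al$, the space is the cohomology of the Grassmannian of planes in
$\C^4$. The fourth power of its ample generator is twice the class of a point,
so hard Lefschetz fails in characteristic $2$.

Recall that the {\em monodromy filtration with center $d$} of a nilpotent
endomorphism $N$ of a module is the unique finite decreasing filtration such
that $N$ raises it by $2$ and $N^j\colon\mathrm{gr}^{d-j}\to\mathrm{gr}^{d+j}$
is bijective for all $j\ge0$.

\begin{Cor}\label{cor:mon}
Let $b,b'\in B^\La(\beta)$ and put $c_n=\dim\HOM(P_b^\La,P_{b'}^\La)_n$. Let
$N$ be the sum of $p_\theta$ and of homogeneous central elements of degree
greater than $2$.
\begin{enumerate}[{\rm(i)}]
\item We have $c_n=c_{2d-n}$, and $c_{n-2}\le c_n$ for $n\le d$. The number of
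Jordan blocks of size $j+1$ of $N$ on $\HOM(P_b^\La,P_{b'}^\La)$ is
$c_{d-j}-c_{d-j-2}$.
\item The grading filtration of $P_b^\La$ is the monodromy filtration of $N$
with center $d$. In particular the latter has semisimple layers.
\item We have $N^dP_b^\La\ne0$ and $N^{d+1}P_b^\La=0$. The Loewy length of
$P_b^\La$ lies between $d+1$ and $2d+1$.
\end{enumerate}
\end{Cor}

\begin{proof}
By \eqref{eq:Gamma}, $N$ raises $\Gamma$ by $2$ and acts as $p_\theta$ on the
associated graded module. Hence Theorem~\ref{th:main} gives (ii). For the same
reason the filtration by degree on $\HOM(P_b^\La,P_{b'}^\La)$ is the monodromy
filtration of $N$, which gives (i). The lowest and highest layers of $P_b^\La$
are in degrees $0$ and $2d$, and $N$ lies in the radical. This gives (iii).
\end{proof}

Let $\xi\in\cor\setminus\{0,1\}$. Consider a cyclotomic Hecke algebra of type
$G(l,1,n)$ over $\cor$ with Hecke parameter $\xi$, whose cyclotomic parameters
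are powers of $\xi$. Let $X_1,\ldots,X_n$ be its Jucys-Murphy elements and put
$Z=X_1\cdots X_n$. Up to a scalar, $Z$ is the image of the full twist of the
braid group. By \cite{BK}, each block is an algebra $\RL(\beta)$ of type
$A^{(1)}$ or $A$, in such a way that
$X_k=\sum_\nu\xi^{\nu_k}(1-x_k)e(\nu)$. The integer $d$ is the weight of the
block.

\begin{Cor}\label{cor:Hecke}
Let $P$ be an indecomposable projective module in a block of weight $d$, and
let $c$ be the eigenvalue of $Z$ on this block. The minimal polynomial of $Z$
on $P$ is $(T-c)^{d+1}$. The monodromy filtration of $Z-c$ on $P$ is the
grading filtration, and the Jordan type of $Z$ on $\Hom(P,P')$ determines the
graded Cartan number of $P$ and any other such module $P'$.
\end{Cor}

\begin{proof}
On the block we have $Z=c\prod_k(1-x_k)$. Apply Corollary~\ref{cor:mon} to
$N=1-c^{-1}Z$ and $\theta=(1,\ldots,1)$.
\end{proof}

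\subsection{The Jantzen filtration}\label{ss:J}
Let $M_k$ be a self-dual simple $R(\beta_k)$-module with $\beta_k\ne0$, for
$1\le k\le m$. Put $\beta=\sum_k\beta_k$ and $M=M_1\circ\cdots\circ M_m$. Fix
integers $c_1<\cdots<c_m$ and a variable $z$ of degree $2$. Let $M_k^z$ be
$\cor[z]\otimes M_k$ with every $x_a$ acting as $x_a+c_kz$ and the other
generators acting as before. This is a module because $Q_{ij}$ depends only on
$u-v$. Taking convolution products over $\cor[z]$, set
$$\bM=M_1^z\circ\cdots\circ M_m^z,\qquad
\bM'=M_m^z\circ\cdots\circ M_1^z.$$
They are free over $\cor[z]$, and $\bM/z\bM=M$.

The $\cor[z]$-module $\HOM_{R(\beta)[z]}(\bM,\bM')$ is free of rank one (see
\S\,\ref{ss:proofJ}). A homogeneous generator $\br$ is the renormalized
R-matrix of \cite{KKK}. The {\em Jantzen filtration} $J^nM$ is the image of
$\br^{-1}(z^n\bM')$ in $M$. Write
$$[M_1]\cdots[M_m]=\sum_bf_b(q)[L_b],$$
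and let $n_0$ and $n_1$ be the smallest and the largest exponent of $q$ that
occur in the $f_b(q)$.

\begin{Thm}\label{th:Jantzen}
We have $J^nM=\Gamma^{n_0+n}M$ for all $n\ge0$.
\end{Thm}

\begin{Cor}\label{cor:R}\hfill
\begin{enumerate}[{\rm(i)}]
\item The layer $J^nM/J^{n+1}M$ is semisimple, and the multiplicity of $L_b$
in it is the coefficient of $q^{n_0+n}$ in $f_b(q)$. In particular the image
of $\br|_{z=0}$ is semisimple.
\item The inverse of $\br$ has a pole of order exactly $n_1-n_0$ at $z=0$.
\item If $m=2$, then $\deg\br=-(\beta_1|\beta_2)-2n_0$.
\item Use $\br$ to regard $\bM'$ as a lattice in $\bM[z^{-1}]$, and let $\bN$
be any graded $R(\beta)[z]$-lattice there. For $n\in\Z$, the image of
$$\bN\cap\sum_{k\in\Z}\bigl(z^k\bM\cap z^{n-k}\bM'\bigr)$$
in $\bN/z\bN$ is $\Gamma^{n_0+n}(\bN/z\bN)$.
\end{enumerate}
\end{Cor}

For $m=2$, parts (ii) and (iii) compute the invariants $\mathfrak{d}$ and
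$\Lambda$ of \cite{KKKO} for every pair of simple modules. Part (iv) applies
to the product of the $M_k^z$ in any order.

\section{Proof of Theorems \ref{th:main} and \ref{th:Jantzen}}

\subsection{Two statements}
We shall derive the theorems from the next two propositions, whose proofs are
postponed to Section~\ref{sec:geom}.

\begin{Prop}\label{prop:global}
Let $\cor=\R$. Let $L$ be a self-dual simple $R(\beta+\gamma)$-module,
$b\in B(\beta)$ and $c\in B(\gamma)$. Then $L[b,c]$ with the operator
$p_\theta\otimes1$ satisfies hard Lefschetz with center $0$ and the
Hodge-Riemann relations.
\end{Prop}

\begin{Prop}\label{prop:local}
Let $\cor=\C$. There are a homogeneous $R(\beta)[z]$-linear map
$\rho\colon\bM\to\bM'$ and an integer $\kappa$ with the following property.
For every $b\in B(\beta)$, there are homogeneous $\cor[z]$-bases $(u_a)$ of
$\bM[b]$ and $(u'_a)$ of $\bM'[b]$, and integers $t_a\ge0$, such that
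$$\rho(u_a)=z^{t_a}u'_a,\qquad\deg u_a=\kappa+t_a.$$
\end{Prop}

All the modules involved are defined over $\Q$. Apart from the Hodge-Riemann
relations, the assertions of Section 3 are unaffected by extension of the base
field. So we may take $\cor=\R$ for Theorem~\ref{th:main} and $\cor=\C$ for
Theorem~\ref{th:Jantzen}.

\subsection{Proof of Theorem \ref{th:main}}
\begin{Lem}\label{lem:zero}
Let $b'\in B^\La(\beta)$. There are $\gamma\in Q^+$ and a self-dual simple
$\RL(\beta+\gamma)$-module $L$ such that a shift of $P_{b'}^\La$ is a direct
summand of the $R(\beta)$-module $e(\beta,\gamma)L$.
\end{Lem}

\begin{proof}
For $w$ in the Weyl group, let $v_w\in V(\La)$ be a non-zero vector of weight
$w\La$, and let $V_w$ be the subspace generated from $v_w$ by the $e_j$. If
$\langle h_i,w\La\rangle\le0$, then $f_iv_w=0$, so $V_w$ is stable under $f_i$.
Otherwise $v_w$ is a multiple of a power of $e_i$ applied to $v_{s_iw}$. Then
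$V_w\subset V_{s_iw}$, and $V_{s_iw}$ is stable under $f_i$. By induction,
every vector $f_{i_n}\cdots f_{i_1}v_1$ lies in some $V_w$.

A shift of $P_{b'}^\La$ is a summand of some
$F_{i_n}^\La\cdots F_{i_1}^\La\cor$. Choose $w$ such that the class of this
module lies in $V_w$, and write $w\La=\La-\beta-\gamma$. The weight $w\La$ has
multiplicity one. Hence, up to shift, $\RL(\beta+\gamma)$ has a single
indecomposable projective module $L=P^\La_{b_0}$. By Theorem~\ref{th:KK}, the
class of $F_{i_n}^\La\cdots F_{i_1}^\La\cor$ is a $\Q(q)$-linear combination of
classes of projective modules $E_{j_1}^\La\cdots E_{j_r}^\La L$. The
indecomposable projective modules have linearly independent classes, so a
shift of $P_{b'}^\La$ is a summand of one of these modules. Each of them is a
summand of $e(\beta,\gamma)L$.

It remains to see that $L$ is simple and self-dual. We have
$$d(\La,\beta+\gamma)=\bigl((\La|\La)-(w\La|w\La)\bigr)/2=0.$$
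Thus $L[b_0]$ has a perfect pairing with center $0$. By Theorem~\ref{th:VV} it
is therefore one-dimensional and in degree zero. Since $L[b]=0$ for
$b\ne b_0$, we get $L=L_{b_0}$.
\end{proof}

Take $\gamma$ and $L$ as in the lemma. The regular module $R(\gamma)$ is a
direct sum of shifts of the $P_c$. Hence the $R(\beta)$-module
$e(\beta,\gamma)L$ is a direct sum of shifts of the modules
$$N_c=\HOM_{R(\gamma)}\bigl(P_c,e(\beta,\gamma)L\bigr)\qquad(c\in B(\gamma)).$$
By the Krull-Schmidt theorem, $q^sP_{b'}^\La$ is a direct summand of $N_c$ for
some $c$ and some $s\in\Z$.

The formula $(u,(1\otimes a_c)v)$ defines a contravariant form on $N_c$ with
center $0$. We have $N_c[b]=L[b,c]$, and this identification respects the
pairings and carries $p_\theta$ to $p_\theta\otimes1$. By
Proposition~\ref{prop:global}, each $N_c[b]$ satisfies hard Lefschetz with
center $0$ and the Hodge-Riemann relations. Since $p_\theta$ is central, the
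same holds for the summand $q^sP_{b'}^\La[b]$, with the restricted pairing.

Take first $b=b'$. The graded dimension of $q^sP_{b'}^\La[b']$ is non-zero. It
is symmetric about $0$ by hard Lefschetz, and about $s+d$ by
Theorem~\ref{th:sym}. Hence $s=-d$, which proves hard Lefschetz with center
$d$ for all $b$.

The restriction of the form of $N_c$ to the summand $q^{-d}P_{b'}^\La$ is
given by a homomorphism $P_{b'}^\La\to q^{2d}(P_{b'}^\La)^*\simeq P_{b'}^\La$
of degree zero. So it is a scalar multiple of the contravariant form of
$P_{b'}^\La$. The scalar is not zero, by the Hodge-Riemann relations for
$b=b'$. This proves Theorem~\ref{th:main}.\qed

\subsection{Proof of Theorem \ref{th:Jantzen}}\label{ss:proofJ}
We first check that $\HOM_{R(\beta)[z]}(\bM,\bM')$ has rank at most one.
Extend scalars to $\cor(z)$. A homomorphism $\bM\to\bM'$ is then the same as a
homomorphism of $\bigotimes_kR(\beta_k)$-modules from $\bigotimes_kM_k^z$ to
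$\bM'$. Its image lies in the subspace where the $x_a$ of the $k$-th block
have generalized eigenvalue $c_kz$, for all $k$. The module $\bM'$ has a
filtration stable under the $x_a$ and indexed by the shuffles of the $m$
blocks. As the $c_k$ are distinct, exactly one shuffle produces these
eigenvalues. So the subspace has dimension $\prod_k\dim M_k$. This is also the
dimension of the absolutely simple module $\bigotimes_kM_k^z$, and the claim
follows.

The map $\rho$ of Proposition~\ref{prop:local} is injective. Hence the
$\HOM$ space is free of rank one, and we may assume that $\rho=z^t\br$ for some
$t\ge0$. Replacing $t_a$ by $t_a-t$ and $\kappa$ by $\kappa+t$, we get
$\br(u_a)=z^{t_a}u'_a$ and $\deg u_a=\kappa+t_a$. As $\br$ is not divisible by
$z$, the minimum of $t_a$ over all $b$ and $a$ is zero. The images of the
$u_a$ form a basis of $M[b]$, whose graded dimension is $f_b(q)$. Therefore
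$\kappa=n_0$, that is,
\begin{equation}\label{eq:normal}
\br(u_a)=z^{t_a}u'_a,\qquad\deg u_a=n_0+t_a.
\end{equation}
Now $(J^nM)[b]$ is spanned by the images of the $u_a$ with $t_a\ge n$. By
\eqref{eq:normal} and \eqref{eq:Gamma} it equals $(\Gamma^{n_0+n}M)[b]$.\qed

\begin{proof}[Proof of Corollary \ref{cor:R}]
Part (i) follows from the theorem. Part (ii) holds because the maximum of the
$t_a$ is $n_1-n_0$.

By \eqref{eq:normal} we have $\deg u'_a=n_0+\deg\br-t_a$. So the largest
exponent in the class of $\bM'/z\bM'$ is $n_0+\deg\br$. For $m=2$ it equals
$-(\beta_1|\beta_2)-n_0$ by \eqref{eq:dual}. This gives (iii).

For (iv), the lattice $\bM'[b]$ has the basis $z^{-t_a}u_a$. The vector
$z^ju_a$ lies in $z^k\bM[b]\cap z^{n-k}\bM'[b]$ exactly when
$n-j-t_a\le k\le j$. Such a $k$ exists exactly when $2j+t_a\ge n$, that is,
when $\deg(z^ju_a)\ge n_0+n$. Thus the sum in (iv), evaluated at $b$, is the
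part of $\bM[b][z^{-1}]$ of degree at least $n_0+n$. We conclude by
\eqref{eq:Gamma}.
\end{proof}

\section{Proof of the two statements}\label{sec:geom}

\subsection{Lusztig's sheaves}\label{ss:Lus}
Let $V$ be a complex $I$-graded vector space of dimension $\beta$. Let
$N_\beta$ be the space of representations of the quiver on $V$, and put
$G_\beta=\prod_iGL(V_i)$. For $\nu\in I^\beta$, let $\tF_\nu$ be the smooth
variety of pairs consisting of $x\in N_\beta$ and an $x$-stable complete graded
flag of type $\nu$. The projection $\pi_\nu\colon\tF_\nu\to N_\beta$ is
projective. Put
$$\cL_\nu=\pi_{\nu*}\cor[\dim\tF_\nu],\qquad
\cL_\beta=\bigoplus_{\nu\in I^\beta}\cL_\nu.$$
We use the following facts.

\begin{enumerate}[{\rm(a)}]
\item (\cite{VV,R12}) There is an isomorphism of graded algebras
$R(\beta)\simeq\Ext^*_{G_\beta}(\cL_\beta,\cL_\beta)$. The element $e(\nu)$ is
the projection onto $\cL_\nu$. Up to a sign independent of $k$ and $\nu$,
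$x_ke(\nu)$ is the equivariant Chern class of the $k$-th tautological line
bundle. Up to sign, $\tau_le(\nu)$ is the equivariant class of a subvariety of
$\tF_{s_l\nu}\times_{N_\beta}\tF_\nu$.
\item (\cite{Lu,VV,R12}) Lusztig's induction functor sends
$\cL_\nu\boxtimes\cL_\mu$ to $\cL_{\nu\mu}$. It induces the inclusion
$R(\beta)\otimes R(\gamma)\subset R(\beta+\gamma)$.
\item (\cite[\S\,9.2]{Lu}, \cite{Sc}) Lusztig's restriction functor sends
$\cL_{\beta+\gamma}$ to a direct sum of shifts of complexes
$\cL_\nu\boxtimes\cL_\mu$. By Verdier duality, so does the right adjoint of
induction.
\end{enumerate}
The extension groups between the unshifted complexes $\pi_{\nu*}\cor$ lie in
even degrees, so no Koszul signs occur in the actions of $R(\beta)$ below.

For a simple perverse sheaf $\cP$ and a complex $K$, put
$$V_\cP(K)=\bigoplus_j\Hom(\cP,\pH^jK).$$
By the decomposition theorem (\cite{BBD}) and (a), the simple perverse sheaves
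occurring in $\cL_\beta$ can be labelled $\cP_b$ ($b\in B(\beta)$) so that
$V_{\cP_b}(\cL_\beta)\simeq L_b$. Their endomorphism rings are $\cor$. If
$P_b\simeq q^mR(\beta)e_b$, then the summand $e_b\cL_\beta$ is $\cP_b[-m]$.

Exchanging the two factors of $\tF_\nu\times_{N_\beta}\tF_{\nu'}$ defines a
graded anti-automorphism $\sigma$ of $R(\beta)$. It is the transposition with
respect to Poincar\'e duality on the $\tF_\nu$, and it fixes the $e(\nu)$ and
the $x_k$.

\begin{Lem}\label{lem:sigma}
We have $\sigma=\psi$ on $e(\nu)R(\beta)e(\nu)$ for every $\nu$.
\end{Lem}

\begin{proof}
Let $g=\sigma\psi$. It is a graded automorphism fixing the $e(\nu)$ and the
$x_k$. We use the intertwiners of \cite[\S\,5.1]{K12}:
$$\vphi_le(\nu)=\begin{cases}
\bigl((x_l-x_{l+1})\tau_l+1\bigr)e(\nu)&\text{if $\nu_l=\nu_{l+1}$,}\\
\tau_le(\nu)&\text{otherwise.}\end{cases}$$
They satisfy the braid relations and $x_{s_l(k)}\vphi_l=\vphi_lx_k$, and
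$\vphi_l^2e(\nu)$ is a non-zero polynomial. The module $R(\beta)e(\nu)$ is free
over $\cor[x_1,\ldots,x_n]$ with basis $\tau_we(\nu)$ ($w\in S_n$), and the
$\vphi_we(\nu)$ form a basis over the fraction field. It follows that the
elements $a\in R(\beta)e(\nu)$ with $x_{s_l(k)}a=ax_k$ for all $k$ are the
polynomial multiples of $\vphi_le(\nu)$. Hence $g$ multiplies $\vphi_le(\nu)$
by a non-zero constant.

Therefore $g(\vphi_we(\nu))=c(w,\nu)\vphi_we(\nu)$, with constants satisfying
$c(vw,\nu)=c(v,w\nu)c(w,\nu)$. If $\nu_l=\nu_{l+1}$, then $(\vphi_l-1)e(\nu)$
and its image under $g$ lie in $(x_l-x_{l+1})R(\beta)$. So does
$(c(s_l,\nu)-1)e(\nu)$, and hence $c(s_l,\nu)=1$.

When equal letters of $\nu$ are consecutive, such $s_l$ generate the
stabilizer of $\nu$. Thus $c(\,\cdot\,,\nu)$ is trivial on this stabilizer. By
conjugation the same holds for every $\nu$. The $\vphi_we(\nu)$ with $w\nu=\nu$
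span $e(\nu)R(\beta)e(\nu)$ over the fraction field, so $g$ is the identity
there.
\end{proof}

\subsection{Proof of Proposition \ref{prop:global}}
Here $\cor=\R$. We need the direct image theorem for Hodge modules in the
following form; see also \cite{dCM}.

\begin{Thm}[\cite{Sa88,Sa90}]\label{th:Saito}
Let $\pi\colon Y\to X$ be a projective morphism of smooth complex algebraic
varieties, and $\eta$ a relatively ample rational class. Let $\cA$ and $\cP$ be
polarized pure Hodge modules with real coefficients on $Y$ and $X$. Assume that
the perverse sheaf of $\cP$ is simple with endomorphism ring $\R$. Give
$H=V_\cP(\pi_*\cA)$ the pairing induced by the two polarizations, with signs
normalized so that $\eta$ is self-adjoint. Then $(H,\eta)$ is a polarized
Hodge-Lefschetz structure.

In particular it satisfies hard Lefschetz with center $0$. If each $H_j$ is of
Hodge type $(p,p)$ for some $p$, it satisfies the Hodge-Riemann relations of
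Definition~\ref{def:HL}.
\end{Thm}

Write $L=L_{b_0}$. Let $\nu\in I^\beta$ and $\mu\in I^\gamma$ be the sequences
used to define $e_b$ and $e_c$. Let $Y$ be the variety of pairs $(x,W)$, where
$x\in N_{\beta+\gamma}$ and $W$ is an $x$-stable graded subspace, of the
dimension which occurs in the middle of a flag of type $\nu\mu$. It is a vector
bundle over a product of Grassmannians, and $\pi_{\nu\mu}$ factors into
projective morphisms
$$\tF_{\nu\mu}\xrightarrow{\ \varpi\ }Y\xrightarrow{\ \pi\ }N_{\beta+\gamma}.$$
The map $\varpi$ is the base change of $\pi_\nu\times\pi_\mu$ by the map from
$Y$ to $[N_\beta/G_\beta]\times[N_\gamma/G_\gamma]$, which is smooth with
connected fibers. Hence $e_b\otimes e_c$ cuts out of $\varpi_*\R$ a shift of a
simple perverse sheaf $\cA$ with endomorphism ring $\R$. By (b), $\pi_*\cA$ is
the induction of $\cP_b\boxtimes\cP_c$, and so
\begin{equation}\label{eq:mult}
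V_{\cP_{b_0}}(\pi_*\cA)=L[b,c]
\end{equation}
as graded spaces. We identify in turn the operator, the Hodge structure and
the pairing on the left-hand side.

\smallskip\noindent
{\em The operator.} By (a), $p_\theta\otimes1$ acts as the cup product with
$\pm\sum_i\theta_ic_1(\mathcal{W}_i)$. Here $\mathcal{W}$ is the tautological
subbundle or quotient bundle of dimension $\beta$. Since all $\theta_i$ are
positive, this class or its negative is ample on the product of Grassmannians.
It is then relatively ample for $\pi$.

\smallskip\noindent
{\em The Hodge structure.} By (a), the algebras $R(\beta+\gamma)$ and
$R(\beta)\otimes R(\gamma)$ act through real linear combinations of classes of
algebraic cycles. Thus their homogeneous elements induce morphisms of Hodge
modules on perverse cohomology, up to Tate twist. In particular the idempotents
$e_b\otimes e_c$ and $e_{b_0}$ make $\cA$ and $\cP_{b_0}$ polarizable pure
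Hodge modules.

The inclusion of $\cP_{b_0}$ given by $e_{b_0}$ is a Hodge class in
$L=V_{\cP_{b_0}}(\cL_{\beta+\gamma})$. It generates the simple module $L$.
Therefore every graded piece of $e(\nu\mu)L$ is of type $(p,p)$ for some $p$.
The same holds for the sub-Hodge structure \eqref{eq:mult}.

\smallskip\noindent
{\em The pairing.} Poincar\'e duality on $\tF_{\nu\mu}$ and a polarization of
$\cP_{b_0}$ give a perfect pairing with center $0$ on $e(\nu\mu)L$. The adjoint
of $a\in e(\nu\mu)R(\beta+\gamma)e(\nu\mu)$ is $\sigma(a)$, which is $\psi(a)$
by Lemma~\ref{lem:sigma}. Over this algebra, $e(\nu\mu)L$ is absolutely simple
or zero. So the pairing is a non-zero multiple of the contravariant form of
$L$.

By Lemma~\ref{lem:sigma} again, Poincar\'e duality identifies the Verdier dual
of the summand $e_b\otimes e_c$ of $\varpi_*\R$ with a shift of the summand
$\psi(e_b)\otimes\psi(e_c)$. Composing with $a_b\otimes a_c$ gives a
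self-duality of $\cA$. As $\cA$ has endomorphism ring $\R$, this self-duality
is a non-zero multiple of a polarization. The pairing that it induces on
\eqref{eq:mult} is a multiple of $(u,(a_b\otimes a_c)v)$, which is the pairing
of \S\,\ref{ss:forms}.

\smallskip
Proposition~\ref{prop:global} now follows from Theorem~\ref{th:Saito}.\qed

\subsection{A local hard Lefschetz theorem}
From now on $\cor=\C$. We view our sheaves as regular holonomic $D$-modules,
and work in equivariant derived categories of algebraic holonomic $D$-modules.
We keep the notation $f_*$, $f^!$ and $\pH^j$.

\begin{Thm}[\cite{Mo}]\label{th:Mo}
Let $f$ be a projective morphism of smooth complex algebraic varieties, $\eta$
a relatively ample class and $\cG$ a semisimple holonomic $D$-module. Then each
$\pH^jf_*\cG$ is semisimple, and
$\eta^j\colon\pH^{-j}f_*\cG\to\pH^jf_*\cG$ is an isomorphism for $j\ge0$.
\end{Thm}

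Let $X$ be a smooth variety with the trivial action of $\Gm$, and let $\cP$ be
a simple holonomic module on $X$. For an equivariant complex $A$ on $X$, let
$\overline{A}$ be its direct image under $X\times B\Gm\to X$, and set
$$W(A)=V_\cP(\overline{A}).$$
It is a graded module over $H^*(B\Gm)=\cor[z]$. If $A$ is a finite direct sum
of shifts of simple equivariant modules, then
$W(A)\simeq\cor[z]\otimes V_\cP(A)$.

The next lemma is a relative form, for holonomic modules, of the fundamental
example of \cite{BL}.

\begin{Lem}\label{lem:local}
Let $E$ be a representation of $\Gm$ with positive weights. Let
$p\colon X\times E\to X$ be the projection and $s$ the zero section. Let $\cF$
be a simple equivariant holonomic module on $X\times E$. Assume that $s^!\cF$
and $p_*\cF$ are direct sums of shifts of simple equivariant modules. Then the
natural map $\rho\colon W(s^!\cF)\to W(p_*\cF)$ is given in suitable
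homogeneous bases by
$$\rho(u_a)=z^{t_a}u'_a,\qquad t_a\ge0,\qquad
\deg u_a=t_a,\qquad\deg u'_a=-t_a.$$
\end{Lem}

\begin{proof}
There is a distinguished triangle $s^!\cF\to p_*\cF\to C\to$, where $C$ is the
direct image of the restriction of $\cF$ to $X\times(E\setminus0)$. If $E=0$,
then $C=0$. Otherwise we describe $\overline{C}$ as follows.

Choose coordinates $y_j$ on $E$ of weights $w_j$, and let $w$ be a common
multiple of the $w_j$. The map $f\colon(y_j)\mapsto(y_j^{w/w_j})$ is finite and
equivariant, from $E$ to a representation $E'$ with all weights equal to $w$,
and $f^{-1}(0)=\{0\}$. The module $f_*\cF$ is semisimple by
Theorem~\ref{th:Mo}. The group $\mu_w\subset\Gm$ acts trivially on $E'$, and
only the $\mu_w$-invariant summand of $f_*\cF$ contributes to $\overline{C}$.
On $X\times(E'\setminus0)$ this summand is the pull-back of $\cG[1]$, for a
semisimple holonomic module $\cG$ on $X\times\mathbf{P}(E')$. So $\overline{C}$
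is the direct image of $\cG[1]$ on $X$, and $z$ acts as a non-zero multiple of
the hyperplane class.

By Theorem~\ref{th:Mo}, the $\pH^j\overline{C}$ are semisimple, and $W(C)$ is
finite-dimensional and satisfies hard Lefschetz for $z$ with center $-1$. All
the terms in the long exact sequence of the triangle are now semisimple, so
the sequence stays exact after applying $\Hom(\cP,\,\cdot\,)$. The module
$W(s^!\cF)$ is free and $W(C)$ is torsion. Hence the connecting map vanishes,
and we get an exact sequence
$$0\to W(s^!\cF)\xrightarrow{\ \rho\ }W(p_*\cF)\to W(C)\to0.$$
Choose homogeneous bases with $\rho(u_a)=z^{t_a}u'_a$. Then
$\deg u_a=\deg u'_a+2t_a$.

If $t_a>0$, then $u'_a$ generates a Jordan block of $W(C)$ with center
$\deg u'_a+t_a-1$. So $\deg u'_a=-t_a$. Suppose that $t_a=0$. The complex
$s^!\cF$ has cohomology in degrees $\ge0$ because $s$ is a closed embedding,
and $p_*\cF$ has cohomology in degrees $\le0$ because $p$ is affine. Therefore
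$0\le\deg u_a=\deg u'_a\le0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Write $V=V^1\oplus\cdots\oplus V^m$ with $V^k$ of dimension $\beta_k$, and put
$$G_0=\prod_kG_{\beta_k},\qquad R_0=\bigotimes_kR(\beta_k),\qquad
\cL_0=\cL_{\beta_1}\boxtimes\cdots\boxtimes\cL_{\beta_m}.$$
Let $t\in\Gm$ act on $V^k$ by $t^{\epsilon c_k}$, with a sign $\epsilon$ to be
chosen. According to the sign of the weights,
$$N_\beta=N_0\oplus N_+\oplus N_-,\qquad N_0=\prod_kN_{\beta_k}.$$
Let $i_\pm\colon N_0\oplus N_\pm\to N_\beta$ be the inclusions and
$p_\pm\colon N_0\oplus N_\pm\to N_0$ the projections. Put
$\Res_\pm=p_{\pm*}i_\pm^!$.

Since $c_1<\cdots<c_m$, the two subspaces $N_0\oplus N_\pm$ consist of the
representations preserving the two opposite flags built from the $V^k$. We
choose $\epsilon$ so that, up to shift, $\Res_-$ is right adjoint to the
induction in the order $(\beta_1,\ldots,\beta_m)$. Then $\Res_+$ is right
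adjoint to the induction in the reverse order.

We define the functor $W$ with $X=N_0$, taking for $\cP$ the exterior product
of the simple perverse sheaves attached to $M_1,\ldots,M_m$.

\begin{Lem}\label{lem:conv}
Up to shifts of grading and the sign of $z$, we have isomorphisms of
$R(\beta)[z]$-modules
$$W(\Res_-\cL_\beta)\simeq\bM,\qquad W(\Res_+\cL_\beta)\simeq\bM'.$$
\end{Lem}

\begin{proof}
The group $\Gm$ acts by scalars on each $V^k$. So it acts trivially on the
varieties $\tF_{\nu^1}\times\cdots\times\tF_{\nu^m}$ with $\nu^k\in I^{\beta_k}$,
and $W(\cL_0)=\cor[z]\otimes M_1\otimes\cdots\otimes M_m$. By (a), the
generators $e(\nu)$ and $\tau_l$ of $R_0$ act as on $\bigotimes_kM_k$, because
they are classes of subvarieties with trivial action. The group $\Gm$ acts with
weight $\epsilon c_k$ on the tautological lines of the $k$-th factor. Hence,
for a suitable sign of $z$, the corresponding generators $x_a$ act as
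$x_a+c_kz$. This shows that $W(\cL_0)\simeq\bigotimes_kM_k^z$, the tensor
product being over $\cor[z]$.

For a $G_0$-equivariant complex $A$ on $N_0$, there is a natural map
$$\Ext^*_{G_0}(\cL_0,A)\otimes_{R_0}W(\cL_0)\longrightarrow W(A).$$
It is bijective for $A=\cL_0$, and hence for direct sums of shifts of summands
of $\cL_0$. By (c) this applies to $A=\Res_\pm\cL_\beta$. By adjunction and
(b), we have up to shift
\begin{align*}
\Ext^*_{G_0}(\cL_0,\Res_-\cL_\beta)&\simeq R(\beta)e(\beta_1,\ldots,\beta_m),\\
\Ext^*_{G_0}(\cL_0,\Res_+\cL_\beta)&\simeq R(\beta)e(\beta_m,\ldots,\beta_1)
\end{align*}
as $(R(\beta),R_0)$-bimodules. The lemma follows.
\end{proof}

Applying the idempotents $e_b$, we obtain
\begin{equation}\label{eq:Wb}
W(\Res_-\cP_b)\simeq\bM[b],\qquad W(\Res_+\cP_b)\simeq\bM'[b],
\end{equation}
with the same shifts as in the lemma. In particular these shifts do not depend
on $b$.

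Now put $E=N_+\oplus N_-^*$. All weights of $\Gm$ on $E$ are positive. Let
$\Phi$ be the Fourier-Laplace transform along $N_-$, from complexes on
$N_0\times N_+\times N_-$ to complexes on $N_0\times E$ (see \cite{KaL}). It is
an exact equivalence on holonomic modules. It lifts to the $\Gm$-equivariant
derived categories, because the pairing between $N_-$ and $N_-^*$ is invariant.

The transform $\Phi$ exchanges the direct image along a vector space with the
$!$-restriction to the origin of the dual space. Together with base change in
the variable $N_+$, this gives isomorphisms
\begin{equation}\label{eq:Fourier}
s^!\Phi K\simeq\Res_-K,\qquad p_*\Phi K\simeq\Res_+K.
\end{equation}
They are natural in the equivariant complex $K$, and hold up to shifts
independent of $K$. Indeed, restricting $\Phi K$ to the origin of $N_-^*$
integrates $K$ along $N_-$, and $s^!$ then restricts to the origin of $N_+$.
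Integrating $\Phi K$ along $N_-^*$ restricts $K$ to the origin of $N_-$, and
$p_*$ then integrates along $N_+$.

Apply $W$ to the natural map $s^!\Phi\cL_\beta\to p_*\Phi\cL_\beta$. By
\eqref{eq:Fourier} and Lemma~\ref{lem:conv}, we get a homogeneous map
$\rho\colon\bM\to\bM'$. It is $R(\beta)[z]$-linear by naturality.

For each $b$, the module $\cF=\Phi\cP_b$ is simple and equivariant. By
\eqref{eq:Fourier} and (c), it satisfies the hypothesis of
Lemma~\ref{lem:local}. Under \eqref{eq:Wb}, the map in that lemma is the map
$\bM[b]\to\bM'[b]$ induced by $\rho$. The gradings of $W(s^!\cF)$ and $\bM[b]$
differ by an integer $\kappa$ which does not depend on $b$. Thus
Lemma~\ref{lem:local} gives bases with $\rho(u_a)=z^{t_a}u'_a$ and
$\deg u_a=\kappa+t_a$.\qed

\medskip
This proves Propositions~\ref{prop:global} and \ref{prop:local}, and with them
Theorems~\ref{th:main} and \ref{th:Jantzen}.

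\end{document}
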